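\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmmain}{Theorem \ref{main}}
\newtheorem*{corgon}{Corollary \ref{gon}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[On Martin's theorem on gonality]{On Martin's theorem on the gonality of very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Martin proved that, for $k\geq 3$, a very general abelian variety of dimension $g\geq 2k-2$ has no positive dimensional orbit of degree $k$ for rational equivalence of zero-cycles. We give a short proof, in which the induction on the dimension is replaced by the computation of the rank of one linear map. The proof only needs the weaker hypothesis $\binom{g-1}{2}\geq 2k-3$. It therefore shows that the gonality of a very general abelian variety grows at least quadratically with its dimension.
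\end{abstract}

\maketitle

\section{Introduction}

Mumford discovered in \cite{Mu} that holomorphic two-forms obstruct rational equivalence of zero-cycles. His theorem limits the size of the fibers of the map
$$A^k\to CH_0(A),\qquad (x_1,\ldots,x_k)\mapsto \{x_1\}+\ldots+\{x_k\},$$
where $A$ is a smooth complex projective variety. These fibers, the \emph{orbits of degree $k$}, are countable unions of subvarieties. They control the \emph{gonality} of $A$, that is, the least gonality of the normalization of an irreducible curve in $A$, because a pencil of degree $k$ on such a curve yields a positive dimensional orbit of degree $k$. When $A$ is an abelian variety, curves can be translated, and the gonality equals the covering gonality of \cite{BDELU}.

For a very general abelian variety of dimension $g$, Pirola \cite{P} excluded positive dimensional orbits of degree $2$ when $g\geq 3$, and Alzati and Pirola \cite{AP} excluded those of degree $3$ when $g\geq 4$. Voisin \cite{V} treated every degree $k$, for $g$ exponentially large in $k$, and conjectured that the gonality exceeds $k$ once $g\geq 2k-1$. Martin deduced this conjecture from the main theorem of \cite{Ma}:

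\begin{theorem}[Martin]\label{martin}
Let $k\geq 3$ and $g\geq 2k-2$. A very general abelian variety of dimension $g$ has no positive dimensional orbit of degree $k$.
\end{theorem}

The purpose of this paper is to give a simpler proof. At no extra cost, it yields a stronger statement.

\begin{thmmain}
Let $g\geq 2$ and $\binom{g-1}{2}\geq 2k-3$. A very general abelian variety of dimension $g$, with any given polarization type, has no positive dimensional orbit of degree $k$.
\end{thmmain}

\begin{corgon}
A very general abelian variety of dimension $g\geq 2$ has gonality at least $2+(g-1)(g-2)/4$.
\end{corgon}

Let us compare the two proofs. Following Pirola and Voisin, Martin specializes the abelian variety until it acquires an elliptic factor, projects a curve contained in an orbit away from that factor, and shows that the image moves when the elliptic curve does. After $g-2$ such steps he reaches an abelian surface, where Mumford's theorem applies. Each step uses Gauss maps, a birational factorization of the projections in families, and Picard varieties. It also requires non-degeneracy conditions, which a second specialization carries through the induction. The extension to orbits of higher dimension in \cite{CMNP} rests on the same induction.

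We keep Martin's idea of applying Mumford's theorem on an abelian surface, but we reach the surface in one step and work with tangent vectors. Fix two holomorphic one-forms on $A$. There are $\binom{g-1}{2}$ directions in moduli in which their periods can be kept constant, and one more direction along the orbit. Differentiating the integrals of the two forms from the origin to the points of the cycle gives a linear map
$$\Psi:\C^{\binom{g-1}{2}+1}\longrightarrow \C^{2n},\qquad n\leq k-1,$$
which we define in Section \ref{prelim}. In Section \ref{special}, Mumford's theorem shows that $\Psi$ is in general not surjective. In Section \ref{rank}, a monodromy argument shows that $\Psi$ is in general injective or surjective. Comparing dimensions proves the theorem. Section \ref{further} records two more consequences.

The monodromy argument comes from functional transcendence. Lemma \ref{ax} is an easy generic form of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem A]{BCFN}, and the idea of its proof is theirs. We prove it in full, so no transcendence theorem is quoted. The work closest to ours in method is Voisin's paper \cite{V26}. She combines infinitesimal invariants with \cite{BCFN}, in a step that she credits to Baldi, to show that a divisor with square zero in the Chow ring of a very general abelian variety of dimension at least $4$ is torsion. Our rank statement is akin to those of Andr\'e, Corvaja and Zannier \cite{ACZ} and Gao \cite{G} for the Betti map; see also \cite{BT} for elliptic integrals. The determinants in Section \ref{special} are a version of the adjoint forms of Collino and Pirola \cite{CP}.

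\section{Preliminaries}\label{prelim}

\subsection{Notation and standard facts}\label{facts}
We work over $\C$, and $CH_0$ has rational coefficients, as in \cite{Ma}. Fix $g\geq 2$ and a polarization type $D=\mathrm{diag}(d_1,\ldots,d_g)$. Let $\mathcal{M}$ be a connected fine moduli space of abelian varieties of this type with level structure. The words \emph{very general} refer to the complement of countably many proper subvarieties of $\mathcal{M}$. If $\A\to S$ is the pullback of the universal family by a dominant morphism from a smooth connected variety $S$, the image of $\pi_1(S)$ has finite index in $\pi_1(\mathcal{M})$. The monodromy is then Zariski dense in the symplectic group, so it acts irreducibly on $H_1(\A_s,\C)$.

We write $\A^k$ for the fiber power over $S$. The pairs of points lying in a common orbit form a countable union of Zariski closed subsets of $\A^k\times_S\A^k$, and likewise for a single variety. For this fact and the next one, see also \cite[Chapter 10]{Vbook}.

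\begin{theorem}[Mumford \cite{Mu}]\label{mumford}
Let $\omega$ be a holomorphic two-form on a smooth projective surface $B$, and let $\omega_k=\sum_i\mathrm{pr}_i^*\omega$ on $B^k$. Let $L$ be a connected complex manifold and $\phi,\phi':L\to B^k$ holomorphic maps such that $\phi(l)$ and $\phi'(l)$ lie in the same orbit for all $l\in L$. Then $\phi^*\omega_k=\phi'^*\omega_k$.
\end{theorem}

This is usually stated for morphisms from a smooth variety. To reduce to that case, note that by Baire's theorem the Zariski closure of $(\phi,\phi')(L)$ consists of equivalent pairs, and apply the usual statement to its smooth locus.

\subsection{A family of curves contained in orbits}\label{setup}
Until the end of the proof of Theorem \ref{main}, we assume that the abelian varieties with a positive dimensional orbit of degree $k$ do not lie in a countable union of proper subvarieties of $\mathcal{M}$.

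Irreducible curves contained in orbits are parametrized by countably many subvarieties of relative Hilbert schemes, so one of these dominates $\mathcal{M}$. Taking a multisection, normalizing the curves and shrinking the base, we obtain:
\begin{itemize}
\item a connected variety $S$, \'etale over $\mathcal{M}$, with its family $\A\to S$;
\item a smooth projective family of connected curves $Y\to S$;
\item an $S$-morphism $x=(x_1,\ldots,x_k):Y\to\A^k$ which maps each $Y_s$ onto a curve contained in an orbit.
\end{itemize}
We first remove the linear relations between the $x_i$.

\begin{lemma}\label{basis}
There are an integer $1\leq n\leq k-1$ and an orthogonal basis $u_1,\ldots,u_k\in\Z^k$ of $\Q^k$ such that the morphisms $p_j=\sum_i u_{ji}x_i:Y\to\A$ satisfy, for all $s\in S$:
\begin{enumerate}
\item[(i)] $(p_1,\ldots,p_n)_*:H_1(Y_s,\Q)\to H_1(\A_s,\Q)^n$ is surjective;
\item[(ii)] $p_j$ is constant on $Y_s$ for $j>n$.
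\end{enumerate}
\end{lemma}

\begin{proof}
The images of $x_*:H_1(Y_s,\Q)\to H_1(\A_s,\Q)\otimes\Q^k$ form a local system on $S$. Since $H_1(\A_s,\Q)$ is absolutely irreducible, they equal $H_1(\A_s,\Q)\otimes U$ for a fixed subspace $U\subset\Q^k$. A morphism from $Y_s$ to an abelian variety is constant exactly when it vanishes on $H_1$. Hence $U\neq 0$. Also $U\neq\Q^k$, because $\sum x_i$ is constant modulo torsion on an orbit, and so is constant on $Y_s$. Take an orthogonal basis of $U$ followed by one of $U^\perp$, for the standard scalar product, and clear denominators.
\end{proof}

\subsection{The linear map}\label{psi}
Write $A_y$ for the abelian variety over $y\in Y$. By (i), the points $0,p_1(y),\ldots,p_n(y)$ are distinct for $y$ in a dense Zariski open set $Y^\circ$. On a small open set $\Delta\subset Y^\circ$ we have
$$A_y=\C^g/(D\Z^g+\tau\Z^g),$$
with $\tau=\tau(y)$ in the Siegel upper half-space. Since $S$ is \'etale over $\mathcal{M}$, we may take $\Delta$ to be a polydisc with coordinates $(\tau,t)$, where $t$ is a coordinate on the curves $Y_s$. Lift $p_1,\ldots,p_n$ to holomorphic maps $\Delta\to\C^g$, and let $Z$ be the $g\times n$ matrix with these columns.

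For $y\in\Delta$ and a complex $2\times g$ matrix $a$ of rank $2$, set
$$T_{y,a}=\{\xi\in T_yY: a\,d\tau(\xi)=0\},\qquad \Psi_{y,a}:T_{y,a}\to M_{2\times n}(\C),\quad \xi\mapsto a\,dZ(\xi).$$
The symmetric matrices $\sigma$ with $a\sigma=0$ form the space $\Sym^2(\ker a)$. Thus
\begin{equation}\label{dim}
T_{y,a}\cong \Sym^2(\ker a)\oplus\C\,\partial_t,\qquad \dim T_{y,a}=\binom{g-1}{2}+1.
\end{equation}

\section{Specialization to an abelian surface}\label{special}

Denote by $w_j$ the columns of a matrix $w\in M_{2\times n}(\C)$, and equip $M_{2\times n}(\C)$ with the non-degenerate alternating form
$$\langle w,w'\rangle=\sum_{j=1}^n|u_j|^{-2}\det(w_j,w'_j).$$
It is the linear counterpart of the symplectic forms in \cite[\S 2.3]{Ma}.

\begin{proposition}\label{perp}
For all $y$, $a$ and $\xi\in T_{y,a}$, we have $\langle\Psi_{y,a}(\partial_t),\Psi_{y,a}(\xi)\rangle=0$.
\end{proposition}

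\begin{proof}
Write $y=(\tau_0,t_0)$. The spaces $T_{y,a}$ form a vector bundle over the set of pairs $(y,a)$. By continuity, we may therefore assume that $\tau_0$ and $a$ have entries in $\Q(\sqrt{-1})$. After multiplying $a$ by a positive integer, $aD$ and $a\tau_0$ have entries in $\Z[\sqrt{-1}]$. Put
$$L=\{(\tau,t)\in\Delta: a\tau=a\tau_0\},\qquad B=\C^2/\Z[\sqrt{-1}]^2.$$
Then $L$ is a connected manifold with $T_yL=T_{y,a}$, and for each $l\in L$ the matrix $a$ defines a homomorphism from $A_l$ to the fixed abelian surface $B$.

Let $\omega$ be the two-form on $B$ given by the determinant. The maps $\phi=(ax_1,\ldots,ax_k):L\to B^k$ and $\phi'(\tau,t)=\phi(\tau,t_0)$ satisfy the hypothesis of Theorem \ref{mumford}, since push-forward preserves rational equivalence. As $\phi'$ does not depend on $t$, we get $(\phi^*\omega_k)(\partial_t,\xi)=0$. The vectors $u_j/|u_j|$ are orthonormal, so
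$$\phi^*\omega_k=\sum_{i=1}^k(ax_i)^*\omega=\sum_{j=1}^k|u_j|^{-2}(ap_j)^*\omega.$$
Evaluate the last sum on $(\partial_t,\xi)$. The terms with $j>n$ vanish by Lemma \ref{basis}(ii), and the others add up to $\langle\Psi_{y,a}(\partial_t),\Psi_{y,a}(\xi)\rangle$.
\end{proof}

\section{Maximal rank and a proof of Martin's theorem}\label{rank}

The remaining ingredient is the following proposition, whose proof does not involve zero-cycles.

\begin{proposition}\label{maxrank}
There is a pair $(y,a)$ such that $\Psi_{y,a}(\partial_t)\neq 0$ and $\Psi_{y,a}$ is injective or surjective.
\end{proposition}

\subsection{A lemma on linear differential equations}
Let $Q$ be a smooth connected variety. Let $f$ be a multivalued holomorphic map from $Q$ to $\GL_N(\C)$ such that $\Omega=df\cdot f^{-1}$ is a matrix of regular algebraic one-forms on $Q$. Continuation along a loop multiplies a branch of $f$ on the right by a constant matrix. Once a branch at a point $q$ is chosen, these matrices form the monodromy group $\Gamma$. For a subvariety $X\ni q$, the loops in $X$ give a subgroup $\Gamma_X\subset\Gamma$.

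\begin{lemma}[after \cite{BCFN}]\label{ax}
For $q$ in a dense Zariski open subset of $Q$, and any branch of $f$ at $q$, there are a smooth connected locally closed subvariety $X\ni q$ and a connected complex Lie subgroup $H\subset\GL_N(\C)$, not necessarily closed, such that:
\begin{enumerate}
\item[(a)] $\ker df_q\subset T_qX$;
\item[(b)] $df_q(T_qX)=f(q)\cdot\Lie H$;
\item[(c)] $\Gamma_X$ is contained in $H$ and is normal in $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $Q$ by a dense Zariski open subset does not change $\Gamma$. We may thus assume that $\Omega:TQ\to\mathfrak{gl}_N(\C)$ has constant rank. Let $K\subset\C(Q)$ be the field of rational functions whose differential vanishes on $\ker\Omega=\ker df$. Differentiating a minimal polynomial shows that $K$ is algebraically closed in $\C(Q)$. After shrinking $Q$, the inclusion of $K$ is therefore induced by a smooth morphism $\pi:Q\to W$ with connected fibers, where $W$ is smooth and $\C(W)=K$. After shrinking $W$, it is a topological fiber bundle \cite[Corollaire 5.1]{Ve}.

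Let $X$ be the fiber of $\pi$ through $q$. By construction $\ker df\subset\ker d\pi$, which gives (a). The homotopy exact sequence of $\pi$ shows that $\Gamma_X$ is normal in $\Gamma$.

The subspaces $\h_r=\Omega(\ker d\pi_r)\subset\mathfrak{gl}_N(\C)$, for $r\in Q$, define a morphism from $Q$ to a Grassmannian. We claim that it is constant on $X$. Locally, $f$ is a submersion onto a submanifold of $\GL_N(\C)$, and $\pi=\bar\pi\circ f$ for a submersion $\bar\pi$ defined on that submanifold. Hence
$$\h_r=(\ker d\bar\pi_{f(r)})\cdot f(r)^{-1}$$
depends locally only on $f(r)$. The ratios of its Pl\"ucker coordinates thus lie in $K=\C(W)$, which proves the claim. Let $\h$ be the value on $X$.

The fiber of $\bar\pi$ through $f(q)$ has tangent space $\h m$ at each of its points $m$. The right-invariant vector fields defined by $\h$ are tangent to this fiber, hence so are their brackets. So $\h$ is the Lie algebra of a connected Lie subgroup $H_0$. Along any path in $X$ starting at $q$, the form $df\cdot f^{-1}$ takes values in $\h$, so $f$ stays in the coset $H_0f(q)$. Therefore $H=f(q)^{-1}H_0f(q)$ contains $\Gamma_X$, and $df_q(T_qX)=\h f(q)=f(q)\cdot\Lie H$.
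\end{proof}

\subsection{Proof of Proposition \ref{maxrank}}
We apply the lemma to a matrix of periods.

\medskip
\noindent\emph{Step (I): The period matrix.}
Let $N=2g+n$ and $\Sigma_y=\{0,p_1(y),\ldots,p_n(y)\}$. The spaces $H^1(A_y,\Sigma_y;\C)$ form an algebraic vector bundle of rank $N$ on $Y^\circ$. The holomorphic one-forms on $A_y$ form an algebraic subbundle, and the Gauss--Manin connection is algebraic. (This is the construction of \cite{KO}, applied to the complex of forms that pull back to zero on the sections $0,p_1,\ldots,p_n$.)

Let $Q$ be the variety of tuples $(y;e_1,\ldots,e_N)$, where $y\in Y^\circ$ and $(e_i)$ is a basis of $H^1(A_y,\Sigma_y;\C)$ whose first two members are holomorphic one-forms. It is a dense Zariski open subset of a vector bundle over $Y^\circ$. So $Q$ is smooth and connected, and the maps $\pi_1(Q)\to\pi_1(Y^\circ)\to\pi_1(S)$ are surjective.

Over $\Delta$, the segments from $0$ to the columns of $(D\ \ \tau\ \ Z)$ form a basis of $H_1(A_y,\Sigma_y;\Z)$. Pairing the $e_i$ with this basis gives an invertible matrix
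\begin{equation}\label{period}
f=\begin{pmatrix} aD\quad a\tau\quad aZ\\ c\end{pmatrix}.
\end{equation}
Here the two rows of $a$ are the coefficients of $e_1,e_2$ as constant forms on $\C^g$, and $c$ consists of the other $N-2$ rows of $f$. The functions $(\tau,t,a,c)$ are coordinates on the part of $Q$ over $\Delta$. The matrix $df\cdot f^{-1}$ is that of the Gauss--Manin connection in the basis $(e_i)$. Hence $f$ extends to a multivalued map on $Q$ to which Lemma \ref{ax} applies.

Monodromy takes loops in $A_y$ to loops, and changes a path from $0$ to $p_j(y)$ by a loop. So each $\delta\in\Gamma$ has the first of the two forms
$$\delta=\begin{pmatrix}\gamma_\delta&*\\0&1_n\end{pmatrix},\qquad \nu(v)=\begin{pmatrix}1_{2g}&v\\0&1_n\end{pmatrix},$$
and the second defines $\nu(v)$ for $v\in V:=M_{2g\times n}(\C)$. We have
\begin{equation}\label{comm}
\delta\,\nu(v)\,\delta^{-1}\nu(v)^{-1}=\nu\big((\gamma_\delta-1)v\big).
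\end{equation}
By \S\ref{facts}, the matrices $\gamma_\delta$, $\delta\in\Gamma$, act irreducibly on $\C^{2g}$. A loop $\ell$ in $Y_s\cap Y^\circ$ has monodromy $\nu(v)$, where the columns of $v$ are the classes $p_{j*}[\ell]$. By Lemma \ref{basis}(i), the group $\Lambda=\{v:\nu(v)\in\Gamma\}$ therefore spans $V$ over $\C$.

Since $p_1$ is not constant on $Y_s$, the condition $a\,dZ(\partial_t)\neq 0$ defines a non-empty open subset of $Q$ over $\Delta$. Choose in it a point $q=(y,a,c)$ where Lemma \ref{ax} holds, and let $X$ and $H$ be as in the lemma. Then $\Psi_{y,a}(\partial_t)\neq 0$. We suppose that $\Psi_{y,a}$ is not injective and prove that it is surjective.

\medskip
\noindent\emph{Step (II): The group $H$ contains $\nu(V)$.}
Let $\xi\neq 0$ lie in $\ker\Psi_{y,a}$. It is not a multiple of $\partial_t$, so $d\tau(\xi)\neq 0$. By \eqref{period}, the tangent vector $(\xi,0,0)$ lies in $\ker df_q$, hence in $T_qX$. Thus $\tau$ is not constant on $X$. The Siegel upper half-space is isomorphic to a bounded domain, and bounded holomorphic functions on the algebraic variety $X$ are constant. So $\tau$ is not single-valued on $X$, and $\gamma_\delta\neq 1$ for some $\delta\in\Gamma_X$.

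The subspace $\sum_{\delta\in\Gamma_X}(\gamma_\delta-1)\C^{2g}$ is therefore non-zero. It is stable under $\Gamma$ because $\Gamma_X$ is normal, so it equals $\C^{2g}$. Applying this to each column gives
\begin{equation}\label{span}
\sum_{\delta\in\Gamma_X}(\gamma_\delta-1)V=V.
\end{equation}

For $\delta\in\Gamma_X$ and $v\in\Lambda$, the commutator \eqref{comm} lies in $\Gamma_X\subset H$ by normality. By \eqref{span}, the additive group $\{v:\nu(v)\in H\}$ then spans $V$, so it is Zariski dense in $V$. The normalizer of $H$ is the stabilizer of $\Lie H$, so it is Zariski closed. It follows that all of $\nu(V)$ normalizes $H$. Consequently the commutator \eqref{comm} lies in $H$ for $\delta\in\Gamma_X$ and \emph{every} $v\in V$. By \eqref{span} again, $\nu(V)\subset H$.

\medskip
\noindent\emph{Step (III): Surjectivity.}
By Step (II), $\Lie H$ contains $\left(\begin{smallmatrix}0&v\\0&0\end{smallmatrix}\right)$ for every $v\in V$. Lemma \ref{ax}(b) gives a tangent vector $(\xi,\dot a,\dot c)$ at $q$ whose image under $df_q$ is $f(q)\left(\begin{smallmatrix}0&v\\0&0\end{smallmatrix}\right)$. By \eqref{period}, the first two rows of this equality read
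$$\dot aD=0,\qquad \dot a\tau+a\,d\tau(\xi)=0,\qquad \dot aZ+a\,dZ(\xi)=(aD\ \ a\tau)\,v.$$
So $\dot a=0$, $\xi\in T_{y,a}$, and $\Psi_{y,a}(\xi)=(aD\ \ a\tau)\,v$. Since $aD$ has rank $2$ and $v$ is arbitrary, $\Psi_{y,a}$ is surjective.\qed

\subsection{Main results}

\begin{theorem}\label{main}
Let $g\geq 2$ and $\binom{g-1}{2}\geq 2k-3$. A very general abelian variety of dimension $g$, with any given polarization type, has no positive dimensional orbit of degree $k$.
\end{theorem}

\begin{proof}
Otherwise we are in the situation of \S\ref{setup}. Take $(y,a)$ as in Proposition \ref{maxrank}. By Proposition \ref{perp}, the image of $\Psi_{y,a}$ lies in the hyperplane orthogonal to the non-zero vector $\Psi_{y,a}(\partial_t)$. So $\Psi_{y,a}$ is not surjective, and must be injective. By \eqref{dim},
$$\binom{g-1}{2}+1\leq 2n-1\leq 2k-3,$$
contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{martin}]
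We have $g\geq 4$, so $\binom{g-1}{2}\geq g-1\geq 2k-3$, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{gon}
A very general abelian variety of dimension $g\geq 2$ has gonality at least $2+(g-1)(g-2)/4$.
\end{corollary}

\begin{proof}
A curve of gonality $k$ gives a positive dimensional orbit of degree $k$. By Theorem \ref{main}, this forces $\binom{g-1}{2}\leq 2k-4$.
\end{proof}

\section{Further consequences}\label{further}

\subsection{Measures of irrationality}
The degree of irrationality of a variety is at least its covering gonality. Hence a very general abelian variety $A$ of dimension $g\geq 2$ satisfies
$$\mathrm{irr}(A)\geq 2+\frac{(g-1)(g-2)}{4}.$$
For $g\geq 9$ this improves the bound $(3g+1)/2$ of \cite{CMNP}.

\subsection{A conjecture of Martin}
The following strengthening of Theorem \ref{martin} is conjectured in \cite[\S 5.3]{Ma}.

\begin{corollary}
If $g\geq k+1$, all orbits of degree $k$ on a very general abelian variety of dimension $g$ are countable.
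\end{corollary}

\begin{proof}
We have $\binom{g-1}{2}-(2k-3)\geq\binom{k}{2}-(2k-3)=(k-2)(k-3)/2\geq 0$.
\end{proof}

Voisin suggested in the introduction of \cite{V} that the orbit of $k\{0_A\}$ should already be countable when $g$ is of the order of $\sqrt{k}$. Theorem \ref{main} confirms this for every orbit of degree $k$.

\end{document}
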